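\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\ph}{\varphi}
\newcommand{\ls}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{On the stability of ground states and modified scattering in the 3D Hartree equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Hartree equation in three space dimensions with repulsive Coulomb self-interaction and a short range potential that has one bound state. Every small solution of finite variance, with no symmetry assumed, is shown to split in the energy space into a ground state and a free wave with a logarithmic phase correction. The correction is generated by the radiation and by the final charge of the ground state. For zero or repulsive potentials we obtain modified scattering for finite variance data of arbitrary size. The proof adapts to a long range problem the method of Kirr and M\i zrak, in which the solution is shadowed by a curve of bound states and the time dependent linearized dynamics is first estimated in localized norms.
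\end{abstract}

\section{Introduction}
This paper describes the large time dynamics of the Hartree, or Schr\"odinger--Poisson, equation with a real short range potential:
\begin{align}
i\partial_tu&=[-\Delta+V(x)]u+(K|u|^2)u,\qquad K\rho=|x|^{-1}*\rho,\qquad x\in\R^3,\label{u}\\
u(0)&=u_0\in\Sigma=\{f\in H^1:\ xf\in L^2\}.\label{ic}
\end{align}
If $-\Delta+V$ has one bound state, then \eqref{u} has a family of small periodic solutions $e^{-iE(m)t}\sqrt m\,\ph_m$, parametrized by their mass $m$. They form the center manifold. We will prove that each small solution has the form
$$u(t)=e^{i\theta(t)}\sqrt{m_+}\,\ph_{m_+}+e^{it\Delta}e^{-\frac i2(\log t)\Phi_+(-i\nabla)}u_++o_{H^1}(1),\qquad t\to\infty,$$
where $\Phi_+(y)=m_+/|y|+K|\hat u_+|^2(y)$. If instead $x\cdot\nabla V\le0$, and in particular if $V=0$, we will prove this formula with $m_+=0$ for \emph{every} $u_0\in\Sigma$. Section \ref{se:main} has the precise statements.

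For short range nonlinearities the stability of small ground states goes back to Soffer and Weinstein \cite{SW} and Pillet and Wayne \cite{PW}. Gustafson, Nakanishi and Tsai \cite{GNT} worked in the energy space and allowed Hartree terms with kernels decaying at least like $|x|^{-2}$. Kirr, M\i zrak and Zarnescu \cite{KZ,KM3,KM} reached subcritical local nonlinearities. The Coulomb kernel lies outside these theories, because the radiation is not asymptotically free \cite{Gl}. The closest long range result with a trapped state that we know is Chen's theorem for the cubic equation on the line \cite{Ch}. There the ground state acts on the radiation through a localized potential, while here it creates the long range field $m(t)/|x|$.

For $V=0$, modified wave operators were constructed in \cite{GO,GV}, and modified scattering for small data was proved by Hayashi and Naumkin \cite{HN}, see also \cite{KP}. For large data there are decay estimates \cite{HO} and, for atoms, time averaged bounds on the local mass \cite{LL}. To our knowledge both asymptotic stability with Coulomb self-interaction and completeness for large data have remained open. Our contribution is to establish the first for small ground states, and the second in $\Sigma$ for zero or repulsive potentials.

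The idea we take from \cite{KM} is the following. The solution is compared with a moving point of the center manifold rather than with a limit that is not yet known to exist. The resulting time dependent potential stays in the linear operator. That operator is estimated first in localized norms, where smallness can be used, and the weights are removed afterwards.

The main obstacle is that our time dependent potential decays only like $|x|^{-1}$, so the estimates of \cite{KM}, and those of \cite{RS,SoWu}, do not apply. We obtain the localized estimate, Theorem \ref{th:lw}, by coupling a virial identity with Kato smoothing. This device is due to Cuccagna and Maeda \cite{CM}, building on \cite{KMM}. We remove the weights with the pseudoconformal law \cite{GV80}. Mass exchanged with the ground state at time $t$ enters that law with a large factor, so the quadratic part of the exchange has to be eliminated. This is done by the classical block diagonalization of the linearized operator. The cubic part is then integrable with a margin $t^{-1/10}$, which comes from the Coulomb repulsion itself.

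In short, we never prove the sharp pointwise decay on which the small data theory rests. Theorem \ref{th:sc} shows that the much weaker pseudoconformal bounds already imply modified scattering. Its proof combines the test function argument of Tsutsumi and Yajima \cite{TY}, a phase built from the current potential as in \cite{HN}, and a truncation based on an inequality of Lions \cite{Li}. It needs no smallness.

\bigskip
\noindent{\bf Notations:} $H=-\Delta+V$, and $P_c$ is its projection on the continuous spectrum;

$\jx=(1+|x|^2)^{1/2}$, $\la f,g\ra=\int\bar fg$, $\|\cdot\|_p$ is the $L^p$ norm and $\|\cdot\|=\|\cdot\|_2$;

$L^2_k$ and $H^2_k$ consist of the $f$ with $\jx^kf\in L^2$, respectively $H^2$;

$\hat f$ is the unitary Fourier transform, and $J=x+2it\nabla=2it\,e^{i|x|^2/4t}\nabla e^{-i|x|^2/4t}$;

$D(\rho,\rho')=\int\rho K\rho'$ and $D(\rho)=D(\rho,\rho)=\frac1{4\pi}\|\nabla K\rho\|^2$;

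$\chi$ is a smooth radial cutoff, $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$;

$\|f\|_{(R)}$ is the norm in $L^2(\{|x|\le2R\})$, and $A\ls A'$ means $A\le CA'$.

\section{The Center Manifold}\label{se:cm}
The function $e^{-iEt}\sqrt m\,\ph$ with $\ph$ real and $\|\ph\|=1$ solves \eqref{u} if
\begin{equation}\label{ev}
[H+mK\ph^2]\ph=E\ph .
\end{equation}
Small solutions of \eqref{ev} bifurcate from the linear ground state under the following hypothesis.

\bigskip
\noindent{\bf (H1)} Assume that
\begin{itemize}
\item[(i)] $V\in C^1$ is real and $|V|+|\nabla V|\ls\jx^{-9}$;
\item[(ii)] zero is a regular point of $H$, i.e. $Hf=0$ has no nonzero solution in $\dot H^1$;
\item[(iii)] $H$ has exactly one negative eigenvalue $E_0$. Its normalized eigenfunction $\psi_0>0$ decays exponentially.
\end{itemize}

We record two consequences. First, for some $c>0$,
\begin{equation}\label{coer}
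\la f,Hf\ra\ge c\|\nabla f\|^2-2|E_0|\,|\la\psi_0,f\ra|^2,\qquad f\in H^1 .
\end{equation}
Indeed, the form $\la f,Hf\ra+2|E_0||\la\psi_0,f\ra|^2$ is nonnegative, and on $\dot H^1$ it is a compact perturbation of $\|\nabla f\|^2$. A null vector satisfies $Hf+2|E_0|\la\psi_0,f\ra\psi_0=0$. Pairing with $\psi_0$ gives $\la\psi_0,f\ra=0$, so $f=0$ by (ii).

Second, $L_0=H-E_0+\psi_0\la\psi_0,\cdot\ra$ is strictly positive, and for integers $|k|\le20$,
\begin{equation}\label{res}
\|(L_0-is)^{-1}\|_{L^2_k\to L^2_k}\ls(1+|s|)^{-1}\quad(s\in\R),\qquad L_0^{-1}:L^2_k\to H^2_k .
\end{equation}
For $k=0$ this is the spectral theorem, which also gives $\|\nabla(L_0-is)^{-1}\|\ls(1+|s|)^{-1/2}$. Both bounds extend to $k>0$ by induction, since $[\Delta,\jx^k]$ is a first order operator with coefficients $O(\jx^{k-1})$. Negative $k$ follow by duality.

\begin{proposition}\label{pr:cm}
There are $m_0>0$ and a smooth map $m\mapsto(\ph_m,E(m))\in H^2_{20}\times\R$, $|m|\le m_0$, of real normalized solutions of \eqref{ev}, with $\ph_0=\psi_0$ and $E(0)=E_0$.
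\end{proposition}
\textbf{Proof:} The map $(m,\ph,E)\mapsto([H+mK\ph^2-E]\ph,\|\ph\|^2-1)$ is polynomial from $\R\times H^2_{20}\times\R$ to $L^2_{20}\times\R$. At $(0,\psi_0,E_0)$ its derivative in $(\ph,E)$ is $(f,e)\mapsto((H-E_0)f-e\psi_0,2\la\psi_0,f\ra)$, which is invertible by \eqref{res}. The implicit function theorem applies. $\Box$

\medskip
For small $m$, perturbation theory shows that $\ph_m$ is the lowest eigenfunction of $H+mK\ph_m^2$. We call $z\ph_{|z|^2}$, $z\in\mathbb C$, a ground state. We decrease $m_0$ below when needed.

\begin{remark}\label{rmk:mp}
If $\|\jx^{16}g\|_6\le1$, expanding the Coulomb kernel for $|x'|\le|x|/2$ and using H\"older's inequality elsewhere gives
\begin{equation}\label{mp}
\Big|Kg-\jx^{-1}\!\int g\Big|\ls\jx^{-2},\qquad\Big|\nabla Kg+x\jx^{-3}\!\int g\Big|\ls\jx^{-3}.
\end{equation}
In particular \eqref{mp} holds for $g=\ph_m^2$. Also $K\ph_m^2\gtrsim\jx^{-1}$.
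\end{remark}

We will need one property of the linearization at a ground state. With $\ph=\ph_m$ put
$$P=1-\ph\la\ph,\cdot\ra,\qquad L=H+mK\ph^2-E(m)+\ph\la\ph,\cdot\ra,\qquad Gf=P[\ph K(\ph Pf)].$$

\begin{proposition}\label{pr:nf}
For $|m|\le m_0$ there is a real valued quadratic form $F_m$, bounded on $L^2_{-13}$ and $C^1$ in $m$ in that norm, whose differential satisfies
\begin{equation}\label{nf}
dF_m(\xi)\big[-iL\xi-imG(\xi+\bar\xi)\big]=2\Im\int\xi\,G\xi,\qquad\xi\in H^2 .
\end{equation}
\end{proposition}
\textbf{Proof:} On pairs of functions let
$$\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\mathcal G=\begin{pmatrix}G&G\\-G&-G\end{pmatrix},\qquad\mathcal H=\sigma_3L+m\mathcal G .$$
The operator $G$ is real and symmetric. It maps $L^2_{-13}$ to $L^2_{13}$, because $K:L^{6/5}\to L^6$. On $L^2$ and $L^2_{\pm13}$ the difference $L-L_0$ is bounded, smooth in $m$, and $O(m)$. By \eqref{res} and Neumann series,
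$$\mathcal X=-\frac1\pi\int_\R(\sigma_3L-is)^{-1}\mathcal G(\mathcal H-is)^{-1}ds$$
converges as an operator from $L^2_{-13}$ to $L^2_{13}$ and is $C^1$ in $m$. Since $L$ is strictly positive, the resolvent identity gives, strongly on $L^2$,
$$\lim_{N\to\infty}\frac1\pi\int_{-N}^N(\mathcal H-is)^{-1}ds=\sigma_3+m\mathcal X .$$
The left side commutes with $\mathcal H$. Hence $[\mathcal H,\mathcal X]=[\sigma_3,\mathcal G]$ for $m\ne0$.

Set $\vec\xi=(\xi,\bar\xi)$ and $F_m(\xi)=\frac12\Re\la\vec\xi,\sigma_3\mathcal X\vec\xi\,\ra$. The direction in \eqref{nf} corresponds to $-i\mathcal H\vec\xi$, and $\sigma_3\mathcal H$ is symmetric. So the left side of \eqref{nf} equals
$$\tfrac12\Re\, i\la\vec\xi,\sigma_3[\sigma_3,\mathcal G]\vec\xi\,\ra=\Re\, i\int(\bar\xi\,G\bar\xi-\xi\,G\xi)=2\Im\int\xi\,G\xi .$$
The case $m=0$ follows by continuity. $\Box$

\section{Main Results}\label{se:main}
We state the results for $t\ge0$. Negative times follow by time reversal.

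\begin{theorem}\label{mt}
Assume (H1). There are $\varepsilon_0,C>0$ such that, whenever $u_0\in\Sigma$ and
$$\|u_0\|_{H^1}(1+\|xu_0\|)\le\varepsilon_0,$$
the solution of \eqref{u}-\eqref{ic} can be written as
\begin{equation}\label{dc}
u(t)=z(t)\ph_{|z(t)|^2}+\eta(t),\qquad z\in C^1([0,\infty),\mathbb C),
\end{equation}
and there exist $m_+\ge0$ and $u_+\in H^1$ with the following properties:
\begin{enumerate}
\item[(i)] $\big||z(t)|^2-m_+\big|\le C(1+t)^{-1}$, and $i\dot z-E(m_+)z\to0$ as $t\to\infty$;
\item[(ii)] $\|\eta(t)\|_6\le C(1+t)^{-1/2}$;
\item[(iii)] with $\Phi_+(y)=m_+/|y|+K|\hat u_+|^2(y)$,
\begin{equation}\label{ms}
\lim_{t\to\infty}\big\|\eta(t)-e^{it\Delta}e^{-\frac i2(\log t)\Phi_+(-i\nabla)}u_+\big\|_{H^1}=0 .
\end{equation}
\end{enumerate}
\end{theorem}

Data close to a ground state select a nearby ground state, so small ground states are asymptotically stable:

\begin{corollary}\label{cor}
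In Theorem \ref{mt}, let $\kappa=\|u_0-z_0\ph_{|z_0|^2}\|_{H^1}$ for some $|z_0|^2\le m_0$. Then
$$\sup_{t\ge0}\|\eta(t)\|_{H^1}+\big|m_+-|z_0|^2\big|\le C\kappa .$$
\end{corollary}

For repulsive potentials no smallness is needed:

\begin{theorem}\label{lt}
Assume (H1)(i) and $x\cdot\nabla V\le0$, for instance $V=0$. For every $u_0\in\Sigma$ there is $u_+\in H^1$ such that \eqref{ms} holds with $\eta=u$ and $m_+=0$.
\end{theorem}

\begin{remark}
The rate in (ii) is slower than the free one, and we claim no rate in \eqref{ms}. Theorem \ref{mt} uses the repulsive sign of the interaction and the absence of excited states. It does not cover an attractive Coulomb nucleus.
\end{remark}

We turn to the proofs. They use the following standard facts, see \cite[Chapters 4--6]{Caz} and \cite{GV80}. Under (H1)(i) the problem \eqref{u}-\eqref{ic} has a unique global solution in $C(\R,\Sigma)$, which depends continuously on $u_0$ and stays in $H^2$ if $u_0\in H^2$. It conserves $\|u\|$ and
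$$\mathcal E(u)=\la u,Hu\ra+\tfrac12D(|u|^2).$$
Moreover, if $i\eta_t=(-\Delta+U)\eta+S$ with $U$ real, the virial identity reads
\begin{align}
\frac d{dt}\Im\int\bar\eta\,\nabla a\cdot\nabla\eta={}&2\int\nabla^2a(\nabla\eta,\nabla\bar\eta)-\frac12\int\Delta^2a\,|\eta|^2-\int\nabla a\cdot\nabla U\,|\eta|^2\nonumber\\
&+\Re\int\bar S\,(2\nabla a\cdot\nabla\eta+\Delta a\,\eta).\label{vir}
\end{align}
For the self-force, symmetrization gives
\begin{equation}\label{sym}
-\int\rho\,\nabla a\cdot\nabla K\rho=\frac12\iint\frac{(\nabla a(x)-\nabla a(x'))\cdot(x-x')}{|x-x'|^3}\rho(x)\rho(x').
\end{equation}

\medskip
\textbf{Proof of Theorem \ref{mt}} Let $\delta=\|u_0\|_{H^1}>0$. The conservation laws give
\begin{equation}\label{apr}
\|u(t)\|_{H^1}\ls\delta,\qquad\|xu(t)\|\le\|xu_0\|+C\delta t .
\end{equation}
If $\|u\|^2\le m_0$, the map $z\mapsto\la\ph_{|z|^2},u\ra$ is a contraction of the disc $|z|^2\le m_0$. Its fixed point $z(t)$ is $C^1$ in $t$ and defines \eqref{dc}. Write $m=|z|^2$, $\ph=\ph_m$ and $\ph'=\partial_m\ph_m$. Then
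$$\la\ph,\eta\ra=0,\qquad m+\|\eta\|^2=\|u_0\|^2,\qquad|z|+\|\eta\|_{H^1}\ls\delta .$$
We have $|u|^2=m\ph^2+\rho_1+\rho$, where $\rho=|\eta|^2$ and $\rho_1=2\Re(\bar z\ph\eta)$. Note that $\int\rho_1=0$. Put
$$\gamma=\int\ph^2K(\rho_1+\rho),\qquad\Psi=K(\rho_1+\rho)-\gamma .$$
Differentiating $z=\la\ph,u\ra$ and using $\la\ph',\ph\ra=0$, we find
\begin{align}
i\dot z&=(E(m)+\gamma)z+r,&r&=\la\ph,\Psi\eta\ra+i\dot m\la\ph',\eta\ra,\label{z}\\
i\eta_t&=(H+K|u|^2)\eta+S,&S&=z\Psi\ph-r\ph-iz\dot m\ph',\label{eta}
\end{align}
and $\dot m=2\Im(\bar zr)$. Near the origin we measure $\eta$ by
$$b=\|\jx^{-4}\eta\|+\|\jx^{-4}\nabla\eta\|,\qquad d=b^2+\|\jx^{-1}\eta\|^2,\qquad\mathcal N=b^2+md .$$
They satisfy
\begin{equation}\label{bd}
d\ls\delta^2,\qquad|z|bd\le\sqrt d\,\mathcal N,\qquad d\ls t^{-2}\|J\eta\|^2\quad(t\ge1).
\end{equation}
The last bound is Hardy's inequality for $\tilde\eta=e^{-i|x|^2/4t}\eta$, since $\|J\eta\|=2t\|\nabla\tilde\eta\|$.

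By Sobolev's inequality and \eqref{mp},
\begin{equation}\label{r1}
|K\rho_1|+\jx|\nabla K\rho_1|\ls|z|b\,\jx^{-2}.
\end{equation}
In $\nabla K\rho(x)$ we use Hardy's inequality for $|x-x'|\le1$, and $\la x'\ra\ls\jx|x-x'|$ otherwise. This gives $|\nabla K\rho|\ls\jx^8d$, and hence
\begin{equation}\label{psi}
\Big|K\rho-\int\ph^2K\rho\Big|\ls\jx^9d,\qquad|\Psi|\ls|z|b+\jx^9d .
\end{equation}
Thus $|r|\ls(|z|b+d)b+|z||r|b$, and the last term is absorbed. We conclude that
\begin{equation}\label{S}
|r|\ls|z|b^2+bd,\qquad|\dot m|\ls mb^2+|z|bd,\qquad\|S\|_{L^2_6}\ls mb+|z|d+bd\ls\delta\sqrt{\mathcal N}.
\end{equation}

\begin{lemma}\label{lm}
Let $t_0=\varepsilon_0/\delta^2\ge1/\varepsilon_0$. If $\varepsilon_0$ is small enough, then for $t'\ge t\ge t_0$,
$$\|J\eta(t)\|^2\ls t,\qquad D(\rho(t))\ls\frac1t,\qquad\int_{t_0}^\infty\frac{\|J\eta(s)\|^2}{s^2}\,ds\ls1,\qquad|m(t)-m(t')|\ls\frac1t .$$
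\end{lemma}

The theorem follows from this lemma. The limit $m_+$ of $m(t)$ exists, and $\|\eta\|_6\ls\|\nabla\tilde\eta\|\ls t^{-1/2}$ for $t\ge t_0$. For $t\le t_0$ the bounds in (i) and (ii) hold because $\delta^2\le1/t_0$. Since $|\gamma|+|r|\ls\sqrt d\to0$, equation \eqref{z} completes (i).

For (iii), write \eqref{eta} as
$$i\eta_t=\Big(-\Delta+K\rho+\frac{m_+}{|x|}\Big)\eta+f,\qquad f=\Big(V+K\rho_1+mK\ph^2-\frac{m_+}{|x|}\Big)\eta+S .$$
By \eqref{mp}, \eqref{r1} and (i), the coefficient of $\eta$ in $f$ is $O(|x|^{-2}+t^{-1}|x|^{-1})$. Together with \eqref{S} this gives $\big\||x|^2(t+|x|)^{-1}f\big\|\ls1/t$. Also $\|\eta\|^2=\|u_0\|^2-m$ converges. Theorem \ref{th:sc} now yields \eqref{ms}.

\medskip
\textbf{Proof of Lemma \ref{lm}} The conclusions pass to limits in $\Sigma$. So we may assume $u_0\in H^2$, by approximating with data whose norms $\|u_0\|_{H^1}$ and $\|xu_0\|$ are no larger. The constants below do not depend on $\varepsilon_0$ or $\delta$.

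\medskip
\textbf{$\bullet$ Estimate for the mass exchange:} Let $\xi=\bar z\eta$, so that $P\xi=\xi$ and $\rho_1=\ph(\xi+\bar\xi)$. Constants added to $\Psi$ do not change $\la\ph,\Psi\eta\ra$, and $\int\xi\,G\bar\xi$ is real. Hence \eqref{psi} and \eqref{S} give
$$\dot m=2\Im\int\xi\,G\xi+O(|z|bd).$$
From \eqref{z} and \eqref{eta},
\begin{gather*}
i\xi_t=L\xi+mG(\xi+\bar\xi)+\mathcal R,\\
\mathcal R=\Psi\xi+mP(\ph K\rho)-\bar zr\ph-im\dot m\ph'-\bar r\eta .
\end{gather*}
By \eqref{psi} and \eqref{S}, $\|\mathcal R\|_{L^2_{-13}}+|\dot m|\ls d$. Also $\|\xi\|_{L^2_{-13}}\le|z|b$. Proposition \ref{pr:nf} therefore shows that $m^*=m-F_m(\xi)$ satisfies
\begin{equation}\label{mstar}
|m^*-m|\ls mb^2,\qquad|\dot m^*|\ls|z|bd\le\sqrt d\,\mathcal N .
\end{equation}

\medskip
\textbf{$\bullet$ Pseudoconformal estimate:} Let $e(m)=\mathcal E(\sqrt m\,\ph_m)$. This function is smooth, and $e'=E$ by \eqref{ev}. In the expansion of the energy the linear terms vanish, by \eqref{ev} and $\la\ph,\eta\ra=0$. Thus
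\begin{equation}\label{en}
\mathcal E(u)-e(m)=\la\eta,H\eta\ra+mD(\ph^2,\rho)+\tfrac12D(\rho_1+\rho).
\end{equation}
Let $\mathcal D=mD(\ph^2,\rho)+\frac12D(\rho)$. By \eqref{r1} and \eqref{mstar},
\begin{equation}\label{en2}
\mathcal E(u)-e(m^*)=\|\nabla\eta\|^2+\int V\rho+\mathcal D+O(mb^2+|z|bd).
\end{equation}
With $\mathcal V=\Im\int\bar\eta\,x\cdot\nabla\eta$ we have $\|J\eta\|^2=\|x\eta\|^2-4t\mathcal V+4t^2\|\nabla\eta\|^2$. Define
$$\mathcal Y(t)=t^{-1}\|x\eta\|^2-4\mathcal V+4t\,[\mathcal E(u)-e(m^*)] .$$
By \eqref{en2},
$$\mathcal Y=4t\,\big[\la\tilde\eta,H\tilde\eta\ra+\mathcal D+O(\delta^2d)\big].$$
Moreover $|\la\psi_0,\tilde\eta\ra|=|\la e^{i|x|^2/4t}\psi_0-\ph,\eta\ra|\ls(t^{-1}+m)b$. So \eqref{coer} and \eqref{bd} give, for small $\varepsilon_0$,
\begin{equation}\label{Yc}
t^{-1}\|J\eta\|^2+t\mathcal D\ls\mathcal Y,\qquad t\ge t_0 .
\end{equation}
By \eqref{apr}, $\|x\eta(t_0)\|\ls\varepsilon_0/\delta$. Since $|\mathcal E(u)|+|e(m^*)|\ls\delta^2$, we get $\mathcal Y(t_0)\ls\varepsilon_0$.

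Now use \eqref{vir} with $a=|x|^2/2$. By \eqref{mp}, $-x\cdot\nabla K\ph^2=K\ph^2+O(\jx^{-2})$. Combining this with \eqref{sym}, \eqref{r1} and \eqref{S}, we obtain
$$\dot{\mathcal V}=2\|\nabla\eta\|^2+\mathcal D+O(\mathcal N),\qquad\frac d{dt}\|x\eta\|^2=4\mathcal V+O(\mathcal N).$$
The energy is conserved and $|\int V\rho|\ls b^2$. Hence, by \eqref{mstar} and \eqref{en2}, the terms $\mathcal D$ cancel in the derivative of $\mathcal Y$:
\begin{equation}\label{Yd}
\dot{\mathcal Y}=-t^{-2}\|J\eta\|^2+O\big((1+t\sqrt d)\,\mathcal N\big).
\end{equation}

\medskip
\textbf{$\bullet$ Localized estimate:} Suppose $\mathcal Y\le1$ on $[t_0,T]$. We claim that
\begin{equation}\label{loc}
\int_I\mathcal N\,dt\ls t_1^{-3/5}\qquad\text{for }I=[t_1,\min\{2t_1,T\}],\quad t_0\le t_1\le T .
\end{equation}
Take $R=t_1^{3/5}$. On $I$ we have $d+\mathcal D\ls1/t_1$, by \eqref{Yc} and \eqref{bd}. The Coulomb energy limits the mass in a ball:
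$$\|\eta\|_{(R)}^4\le4R\,D(\rho)\ls t_1^{-2/5}.$$
Since $2it\nabla\eta=J\eta-x\eta$, it follows that
$$\|\nabla\eta\|_{(R)}^2\ls t_1^{-1}+(R/t_1)^2\,t_1^{-1/5}\ls t_1^{-1}.$$

Apply Theorem \ref{th:lw} to \eqref{eta} with $W=K|u|^2$. Its hypotheses hold because $\|W\|_\infty+\|\nabla W\|_\infty\ls\delta^2$ and $|\la\psi_0,\eta\ra|=|\la\psi_0-\ph,\eta\ra|\ls mb$. With the multiplier $a$ of \eqref{a}, the bounds above and \eqref{S} give
\begin{equation}\label{loc1}
\int_I\Big(c\,b^2-\int\rho\,\nabla a\cdot\nabla W\Big)dt\le Ct_1^{-3/5}+C\delta^2\int_I\mathcal N\,dt .
\end{equation}
We bound the three parts of the force from below.

Since $\nabla^2a\ge-C/R$, formula \eqref{sym} shows that $K\rho$ contributes at least $-CD(\rho)/R$. By \eqref{r1}, $K\rho_1$ contributes $O(|z|bd)=O(\delta\mathcal N)$. For the ground state,
$$-\nabla a\cdot\nabla K\ph^2\ge\tfrac12\jx^{-2}-C\jx^{-8}-CR^{-1}K\ph^2 .$$
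Indeed, for $|x|\le R$ the left side is at least $|x|^2\jx^{-4}-C\jx^{-3}$, by \eqref{mp}. For $|x|\ge R$ it is $O(\jx^{-2})$, and there $\jx^{-2}\ls R^{-1}K\ph^2$. Altogether,
$$-\int\rho\,\nabla a\cdot\nabla W\ge\tfrac12m\|\jx^{-1}\eta\|^2-C\delta\mathcal N-C\mathcal D/R .$$
We insert this in \eqref{loc1} and absorb the terms $\delta\mathcal N$. Since $\int_I\mathcal D/R\,dt\ls t_1^{-3/5}$, this proves \eqref{loc}.

\medskip
\textbf{$\bullet$ Closing the estimates:} On $I$ we have $t\sqrt d\ls t_1^{1/2}$. By \eqref{loc}, the error in \eqref{Yd} has integral $O(t_1^{-1/10})$ over $I$. Summing over $t_1=2^jt_0$,
$$\mathcal Y(T)+\int_{t_0}^Tt^{-2}\|J\eta\|^2dt\ls\varepsilon_0+t_0^{-1/10}\ls\varepsilon_0^{1/10}.$$
For small $\varepsilon_0$ this gives $\mathcal Y(T)\le1/2$. By continuity, $\mathcal Y\le1$ on $[t_0,\infty)$. The first three bounds of the lemma now follow from \eqref{Yc} and the last display.

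Finally, \eqref{mstar} and \eqref{loc} give $|m^*-m|\ls1/t$ and $\int_t^\infty|\dot m^*|\ls t^{-11/10}$. This is the fourth bound. Lemma \ref{lm} and Theorem \ref{mt} are proved. $\Box$

\medskip
\textbf{Proof of Corollary \ref{cor}} The fixed point $z$ is a Lipschitz function of $u$, so $|z(0)-z_0|+\|\eta(0)\|_{H^1}\ls\kappa$. Since $e'=E$ and $\|u\|^2=m+\|\eta\|^2$, identity \eqref{en} gives
$$\mathcal E(u)-e(\|u\|^2)=\la\eta,L\eta\ra+\tfrac12D(\rho_1+\rho)+O(\|\eta\|^4).$$
The left side is conserved. The right side is comparable to $\|\eta\|_{H^1}^2$, because $L$ is strictly positive and differs from $-\Delta$ by a bounded operator. Thus $\|\eta(t)\|_{H^1}\ls\kappa$. Conservation of mass then gives $|m_+-m(0)|\ls\kappa^2\ls\kappa$. $\Box$

\medskip
\textbf{Proof of Theorem \ref{lt}} The hypotheses imply $V\ge0$. Use \eqref{vir} for $u$ with $a=\jx$. This function is convex, and $-\Delta^2a=15\jx^{-7}$. By \eqref{sym} and $x\cdot\nabla V\le0$, every term on the right is nonnegative. Since $u$ is bounded in $H^1$,
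$$\int_0^\infty\!\!\int\jx^{-7}|u|^2\,dx\,dt<\infty .$$
With $a=|x|^2/2$ and conservation of energy we get the pseudoconformal law
$$\frac d{dt}\Big[\frac{\|Ju\|^2}t+4t\int V|u|^2+2tD(|u|^2)\Big]=-\frac{\|Ju\|^2}{t^2}+4\int(V+x\cdot\nabla V)|u|^2 .$$
The last term is integrable in time, and the three terms in brackets are nonnegative. Hence \eqref{hyp} holds with $\eta=u$ and $t_0=1$. Theorem \ref{th:sc} applies with $\mu=0$ and $f=Vu$. $\Box$

\section{Linear Estimates}\label{se:lin}
It remains to prove the two results on time dependent potentials used above. We begin with what is known for $H$. Under (H1), the limiting absorption principle and the low and high energy resolvent estimates \cite{Ag,JK} give
\begin{equation}\label{lap}
\sup_{\Im\lambda\ne0}\|\jx^{-2}(H-\lambda)^{-1}P_c\jx^{-2}\|_{L^2\to L^2}<\infty .
\end{equation}
The kernel of $R_0=(-\Delta-\lambda)^{-1}$ is bounded by $(4\pi|x-x'|)^{-1}$, so $\jx^{-2}R_0\jx^{-3/4}$ is Hilbert--Schmidt uniformly in $\lambda$. The identity
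$$(H-\lambda)^{-1}P_c=P_cR_0-(H-\lambda)^{-1}P_cVR_0$$
then shows that the weight on the right in \eqref{lap} can be replaced by $\jx^{-3/4}$.

By Kato's theorem \cite{Ka}, \eqref{lap} implies $\int\|\jx^{-2}e^{-itH}P_cf\|^2dt\ls\|f\|^2$. Plancherel's theorem in time bounds the Duhamel term. Hence solutions of $i\zeta_t=H\zeta+g$ on $I=[t_1,t_2]$ satisfy
\begin{equation}\label{kato}
\int_I\|\jx^{-2}P_c\zeta\|^2dt\ls\|\zeta(t_1)\|^2+\int_I\|\jx^{3/4}g\|^2dt .
\end{equation}

We extend this to small time dependent potentials on which no spatial decay is imposed. Their effect at large distances appears as an explicit force term. For $B\ge1$ and $R\ge2B$ let
\begin{equation}\label{a}
a(x)=\chi(x/R)\,B^2\la x/B\ra .
\end{equation}
Uniformly in $B$ and $R$ we have $|\nabla a|\ls\min\{|x|,B\}$ and $|\nabla^2a|\ls1$. For $|x|\le R$,
$$\nabla a=x\la x/B\ra^{-1},\qquad\nabla^2a\ge\la x/B\ra^{-3},\qquad-\Delta^2a=15B^{-2}\la x/B\ra^{-7}.$$
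For $|x|\ge R$, $|\nabla^ja|\ls BR^{1-j}$.

\begin{theorem}\label{th:lw}
Assume (H1). There are $B\ge1$ and $\varepsilon_1,c,C>0$ with the following property. Let $\eta\in C(I,H^2)\cap C^1(I,L^2)$ solve
$$i\eta_t=(H+W(t,x))\eta+S$$
on $I=[t_1,t_2]$, where $W$ is real, $\nabla W$ is bounded and $|W|\le\varepsilon_1$. Put $b=\|\jx^{-4}\eta\|+\|\jx^{-4}\nabla\eta\|$, and assume $|\la\psi_0,\eta\ra|\le\varepsilon_1b$ on $I$. Then for every $R\ge2B$,
\begin{multline*}
\int_I\Big(c\,b^2-\int|\eta|^2\,\nabla a\cdot\nabla W\Big)dt\le C\sup_I\big(\|\eta\|_{(R)}\|\nabla\eta\|_{(R)}+b^2\big)\\
+C\int_I\Big(\frac{\|\nabla\eta\|^2_{(R)}}R+\frac{\|\eta\|_{H^1}^2}{R^3}+\|S\|_{L^2_5}^2\Big)dt .
\end{multline*}
\end{theorem}

\textbf{Proof of Theorem \ref{th:lw}} In this proof only the constants written $C_B$ depend on $B$. Let $A$ denote the right side of the claimed estimate with $C=1$. Put $b_0=\|\jx^{-4}\eta\|$ and
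$$n^2=\int\la x/B\ra^{-3}|\nabla\eta|^2+B^{-2}\la x/B\ra^{-7}|\eta|^2,$$
so that $b\le C_Bn$.

The first two terms on the right of \eqref{vir} add up to at least
$$2n^2-C_B\big(R^{-1}\|\nabla\eta\|_{(R)}^2+R^{-3}\|\eta\|_{H^1}^2\big).$$
The term containing $V$ is bounded by $Cb_0^2$. The source term is bounded by $Cb\|S\|_{L^2_5}\le n^2+C_B\|S\|_{L^2_5}^2$. Integrating over $I$,
\begin{equation}\label{v1}
\int_I\Big(n^2-\int|\eta|^2\,\nabla a\cdot\nabla W\Big)dt\le C\int_Ib_0^2\,dt+C_BA .
\end{equation}

To estimate $b_0$, let $\chi_B=\chi(\cdot/B)$ and $\zeta=\chi_B\eta$. Then $i\zeta_t=H\zeta+g$ with $g=[\Delta,\chi_B]\eta+\chi_B(W\eta+S)$, and
$$\|\jx^{3/4}g\|\le(CB^{-1/4}+C_B\varepsilon_1)\,n+\|S\|_{L^2_5}.$$
We also have
$$\|\jx^{-4}(\eta-\zeta)\|\le CB^{-3}n,\qquad|\la\psi_0,\zeta\ra|\le(CB^{-3}+C_B\varepsilon_1)\,n,\qquad\|\zeta\|\le C_Bb .$$
Therefore \eqref{kato} gives
$$\int_Ib_0^2\,dt\le(CB^{-1/2}+C_B\varepsilon_1^2)\int_In^2dt+C_BA .$$
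Choose $B$ large, and then $\varepsilon_1$ small. The first term on the right of \eqref{v1} is then at most $\frac12\int_In^2dt+C_BA$. Since $b\le C_Bn$, the theorem follows. $\Box$

\medskip
Our second result gives the asymptotics in unweighted norms. It assumes no smallness.

\begin{theorem}\label{th:sc}
Let $\mu\ge0$ and $t_0\ge1$. Let $\eta\in C([t_0,\infty),\Sigma)$ solve
$$i\eta_t=\big(-\Delta+K|\eta|^2+\mu/|x|\big)\eta+f,\qquad f\in C([t_0,\infty),L^2).$$
Assume that $\|\eta(t)\|$ converges, that $\big\||x|^2(t+|x|)^{-1}f\big\|\ls1/t$, and that
\begin{equation}\label{hyp}
\|J\eta\|^2\ls t,\qquad D(|\eta|^2)\ls\frac1t,\qquad\int_{t_0}^\infty\frac{\|J\eta\|^2}{t^2}\,dt<\infty .
\end{equation}
Then \eqref{ms} holds for some $u_+\in H^1$, with $\Phi_+=\mu/|y|+K|\hat u_+|^2$.
\end{theorem}

\textbf{Proof of Theorem \ref{th:sc}} Define $w$ by
$$\eta(t,x)=(2it)^{-3/2}e^{i|x|^2/4t}\,w(t,x/2t),$$
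and define $\tilde f$ from $f$ in the same way. This change of variables is unitary, and
$$iw_t=-\frac1{4t^2}\Delta w+\frac1{2t}\Phi w+\tilde f,\qquad\Phi(t,y)=K|w|^2+\frac\mu{|y|}.$$
Since $\|\nabla w\|=\|J\eta\|$ and $D(|w|^2)=2tD(|\eta|^2)$, the hypotheses become
\begin{equation}\label{hw}
\|\nabla w\|\ls t^{1/2},\quad\int_{t_0}^\infty\frac{\|\nabla w\|^2}{t^2}dt<\infty,\quad\|\nabla K|w|^2\|\ls1,\quad\Big\|\frac{|y|^2}{\la y\ra}\tilde f\Big\|\ls\frac1{t^2}.
\end{equation}
The bound on the Coulomb energy has two consequences:
\begin{equation}\label{two}
\int_{|y|\le2\ell}|w|^2\ls\ell^{1/2},\qquad4\pi\int|w|^3=\int\nabla K|w|^2\cdot\nabla|w|\ls\|\nabla w\|.
\end{equation}
The second is the inequality of Lions \cite{Li}. We will also use, for real Lipschitz weights $\omega$,
\begin{equation}\label{flux}
\frac d{dt}\int\omega|w|^2=\frac1{2t^2}\Im\int\bar w\,\nabla\omega\cdot\nabla w+2\Im\int\omega\,\bar w\tilde f .
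\end{equation}

\medskip
\textbf{$\bullet$ Convergence modulo a phase:} Let
$$\Theta(t)=\int_{t_0}^t\frac{\Phi(s)}{2s}\,ds,\qquad v=e^{i\Theta}w .$$
By \eqref{hw} there are times $\tau\to\infty$ with $\|\nabla w(\tau)\|=o(\tau^{1/2})$. For such a $\tau$ put $\ell=\tau^{-1/4}$ and
$$\phi=\big(1-\chi(y/\ell)\big)\,w(\tau)\min\Big\{1,\frac{\tau^{1/2}}{|w(\tau)|}\Big\}.$$
Truncation of the modulus is $1$-Lipschitz, so $\|\nabla\phi\|+\|\phi\|_\infty\ls\tau^{1/2}$. By \eqref{two},
\begin{equation}\label{app}
\|\phi-w(\tau)\|^2\ls\ell^{1/2}+\tau^{-1/2}\|w(\tau)\|_3^3\longrightarrow0 .
\end{equation}

For $t\ge\tau$ let $\phi(t)=e^{-i[\Theta(t)-\Theta(\tau)]}\phi$. It vanishes for $|y|\le\ell$. By \eqref{hw},
$$\|\nabla\phi(t)\|\ls\|\nabla\phi\|+\big(\|\phi\|_\infty+\ell^{-2}\big)\log\frac t\tau\ls\tau^{1/2}\Big(1+\log\frac t\tau\Big).$$
The potential cancels when we differentiate the pairing with $w$:
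$$\frac d{dt}\la\phi(t),w(t)\ra=-\frac i{4t^2}\la\nabla\phi(t),\nabla w\ra-i\la\phi(t),\tilde f\ra .$$
The integral $\int_\tau^\infty\tau t^{-2}(1+\log(t/\tau))^2dt$ is finite and independent of $\tau$. So the Cauchy--Schwarz inequality gives
$$\sup_{t\ge\tau}\big|\la\phi(t),w(t)\ra-\la\phi,w(\tau)\ra\big|\ls\Big(\int_\tau^\infty\frac{\|\nabla w\|^2}{t^2}dt\Big)^{1/2}+\frac1{\ell^2\tau}\longrightarrow0 .$$
With \eqref{app} this says that
$$\sup_{t\ge\tau}\big|\la v(\tau),v(t)\ra-\|v(\tau)\|^2\big|\to0 .$$
Since $\|v(t)\|$ converges, $\sup_{t\ge\tau}\|v(t)-v(\tau)\|\to0$ along our sequence of times. Hence $v(t)$ converges in $L^2$ to some $v_\infty$.

\medskip
\textbf{$\bullet$ Identification of the phase:} We have $|w(t)|^2\to|v_\infty|^2$ in $L^1$. By Fatou's lemma $D(|v_\infty|^2)<\infty$, so $v_\infty$ also satisfies the first bound in \eqref{two}. Let $\Phi_+=K|v_\infty|^2+\mu/|y|$.

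Fix a ball, and let $g$ be a real function supported in it with $|g|\le1$. Then $Kg$ is bounded and Lipschitz, uniformly in $g$. For fixed $t$ take $\ell=t^{-1/4}$ and $\omega=(1-\chi(y/\ell))Kg$, and integrate \eqref{flux} over $[t,\infty)$. Using \eqref{two} on the region $|y|\le2\ell$, we get
$$\Big|\int Kg\,\big(|w(t)|^2-|v_\infty|^2\big)\Big|\ls\ell^{1/2}+\ell^{-1}t^{-1/2}+\ell^{-2}t^{-1}\ls t^{-1/8}.$$
Thus $\Phi(t)-\Phi_+=O(t^{-1/8})$ in $L^1$ of every ball. It follows that $\Theta(t)-\frac12(\log t)\Phi_+$ converges almost everywhere to a real function $\Theta_\infty$. Set $w_+=e^{-i\Theta_\infty}v_\infty$, so that $|w_+|=|v_\infty|$. By dominated convergence,
\begin{equation}\label{wl}
\big\|w(t)-e^{-\frac i2(\log t)\Phi_+}w_+\big\|\to0 .
\end{equation}

\medskip
\textbf{$\bullet$ Convergence in $L^2$ and $H^1$:} The Fourier transform of $e^{-it\Delta}\eta$ is $e^{i\Delta/4t}w$. For $h\in C_c^\infty(\R^3\setminus\{0\})$ we have $h\nabla\Phi_+\in L^2$, and therefore
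$$\big\|(e^{i\Delta/4t}-1)\,e^{-\frac i2(\log t)\Phi_+}h\big\|\le C_h\,t^{-1/2}(1+\log t)\to0 .$$
By density the left side also tends to zero for $h=w_+$. With \eqref{wl} this shows that
$$q(t):=e^{\frac i2(\log t)\Phi_+}e^{i\Delta/4t}w(t)\to w_+\quad\text{in }L^2 .$$

It remains to prove $yq(t)\to yw_+$ in $L^2$. Since $yw\in L^2$, \eqref{flux} extends by truncation to $\omega=(|y|-N)_+^2$ with $N\ge1$. By \eqref{hw} it gives
$$\|(|y|-N)_+w(t)\|\le\|(|y|-N)_+w(s)\|+Cs^{-1/2},\qquad t\ge s\ge t_0,$$
with $C$ independent of $N$. Taking first $s$ and then $N$ large, we see that the tails of $yw(t)$ are uniformly small for large $t$. Hence $yw_+\in L^2$ and $\|yw(t)\|\to\|yw_+\|$.

Finally, $2it\nabla\eta=J\eta-x\eta$ implies
$$\|yq\|=\|\nabla\eta\|=\|yw\|+O(t^{-1/2}).$$
So $yq(t)$ converges weakly to $yw_+$ and the norms converge. The convergence is therefore strong. This is \eqref{ms} with $\hat u_+=w_+$. $\Box$

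\end{document}
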